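\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defn}[teo]{Definition}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{coro}{Corollary}
\newtheorem*{inv}{Invariance Principle}
\newtheorem{corol}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Density of non-uniform hyperbolicity in $PH^r_\omega(M)$]{Non-uniform hyperbolicity is $C^r$-dense among all partially hyperbolic symplectic diffeomorphisms}
\author{Claude}
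\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every partially hyperbolic symplectic diffeomorphism is a $C^r$ limit of non-uniformly hyperbolic ones, for $1\le r\le\infty$. The center bundle may have any dimension, and no accessibility, bunching, pinching or periodic point is assumed. More precisely, in both the symplectic and the volume-preserving settings, a suitable random smooth perturbation almost surely has simple Lyapunov spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A volume-preserving diffeomorphism is \emph{non-uniformly hyperbolic} if none of its Lyapunov exponents vanishes, at almost every point. Pesin \cite{P} derived from this condition the existence of stable manifolds and of ergodic components of positive volume, and Katok \cite{K} the existence of many periodic orbits. One would therefore like to know when it can be achieved by a small perturbation.

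In general it cannot, because of persistent quasi-periodic tori \cite{Y}. For partially hyperbolic systems the question concerns only the center exponents. Shub and Wilkinson \cite{SW} and Baraviera and Bonatti \cite{BB} showed how to change their sum, and Avila, Crovisier and Wilkinson \cite{ACW} settled the volume-preserving problem in the $C^1$ topology. For symplectic maps that sum is always zero. In fact, Bochi \cite{B} proved that the center exponents of a $C^1$-generic partially hyperbolic symplectic diffeomorphism vanish, for a suitable choice of the splitting.

For $r\ge2$ the main tool has been the Invariance Principle of Ledrappier \cite{L}, in the forms developed in \cite{BGV,AV,ASV}. Marin \cite{M} used it to prove that a partially hyperbolic symplectic diffeomorphism is $C^r$-approximated by non-uniformly hyperbolic ones provided that it is accessible, has 2-dimensional center, satisfies pinching and bunching conditions, and has a periodic point. Liang, Marin and Yang \cite{LMY,LMY2} added openness and continuity statements. The recent survey \cite[Section 7]{MP} states the density theorem for accessible, center-bunched maps with 2-dimensional center and a periodic point. There are related results for skew products with surface fibers \cite{OP} and for ergodic random products of diffeomorphisms \cite{BM}.

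We show that none of these hypotheses is needed.

\begin{teoA}
Let $1\le r\le\infty$. Every partially hyperbolic symplectic $C^r$ diffeomorphism of a closed manifold can be $C^r$-approximated by non-uniformly hyperbolic symplectic diffeomorphisms.
\end{teoA}

This follows from Theorem B below, which says that \emph{simple} Lyapunov spectrum is $C^r$-dense among partially hyperbolic maps, whether symplectic or volume-preserving. Marin, Obata and Poletti \cite{MOP} obtained simplicity along the strong bundles, on open sets, near maps that are already stably ergodic and non-uniformly hyperbolic and satisfy bunching and continuity conditions. We do not prove openness or ergodicity. In the volume-preserving case we do not exclude that one of the simple exponents is zero.

Several ingredients come from earlier work. A local perturbation at a slowly recurrent node of an $su$-path has a definite effect there and an exponentially small one elsewhere; this is the mechanism of \cite{DW,ASV,M}. Viana \cite{V} combined Ledrappier's theorem with holonomies defined only on Pesin blocks. Random perturbations were used to produce accessibility in \cite{LZ}, and at infinitely many scales to produce non-integrability in \cite{TZ}. The new step is to replace accessibility by a compactness property of the operator that averages along $su$-paths. Its proof is modeled on the theorem of Alon and Roichman \cite{AR} on random Cayley graphs, as proved by Landau and Russell \cite{LR} using matrix concentration.

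Since no periodic point is assumed, we can deduce that periodic points exist.

\begin{coro}
For $2\le r\le\infty$, the hyperbolic periodic points of a $C^r$-generic partially hyperbolic symplectic diffeomorphism are dense.
\end{coro}

\section{Preliminaries and Statements}

Throughout, $M$ is a closed connected manifold of dimension $d$ with a volume form $\mu$ or a symplectic form $\omega$. In the second case $\mu$ is the associated volume. The symbol $*\in\{\mu,\omega\}$ indicates the structure under consideration, and maps and charts that preserve it are called \emph{conservative}. In conservative charts, derivatives of conservative maps lie in the group $\G=SL(d,\R)$ or $\G=Sp(d,\R)$. Our standard symplectic form is $\sum_{i\le d/2}dx_i\wedge dx_{d+1-i}$.

A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s$ and $E^u$ non-zero, and a Riemannian metric such that
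\[
|Df\,\xi^s|<|Df\,\xi^c|<|Df\,\xi^u|\quad\text{and}\quad |Df\,\xi^s|<1<|Df\,\xi^u|
\]
for all unit vectors $\xi^s,\xi^c,\xi^u$ in the three bundles at a common point. We write $W^s$, $W^u$ for the strong foliations and $PH^r_*(M)$ for the space of conservative partially hyperbolic $C^r$ diffeomorphisms.

A point $x$ is \emph{regular} for a diffeomorphism $g$ if there is an invariant splitting $\bigoplus_\lambda E^\lambda$ along its orbit, with projections $\pi_\lambda$, such that for every $\epsilon>0$
\begin{equation}\label{reg}
\|Dg^n\,\pi_\lambda(g^ix)\|\le C(x,\epsilon)\,e^{\lambda n+\epsilon(|n|+|i|)}\qquad(n,i\in\mathbb Z).
\end{equation}
The numbers $\lambda$ are the Lyapunov exponents. If $g$ is conservative, almost every point is regular \cite{BP}. Symbols such as $E^{\le\lambda}$ and $\pi_{<\lambda}$ denote the corresponding sums. We identify $E^\lambda$ with both $E^{\le\lambda}/E^{<\lambda}$ and $E^{\ge\lambda}/E^{>\lambda}$.

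\begin{teoB}
Let $2\le r\le\infty$ and $*\in\{\mu,\omega\}$. Every $f\in PH^r_*(M)$ can be $C^r$-approximated by maps $g\in PH^r_*(M)$ such that
\begin{enumerate}[label=\emph{(\alph*)}]
\item $g$ has $d$ distinct Lyapunov exponents at almost every point;
\item up to a null set, $M$ is a finite or countable union of invariant sets of positive volume on which $g$ is ergodic.
\end{enumerate}
\end{teoB}

\subsection{Foliation boxes}
Fix $f\in PH^r_*(M)$, $r\ge2$, and a metric as above in which the three bundles are nearly orthogonal. Let $\cU$ consist of the conservative $C^2$ diffeomorphisms $g$ in a small $C^1$ neighborhood of $f$ such that the $C^2$ norms of $g^{\pm1}$ are at most twice those of $f^{\pm1}$. Unless stated otherwise, constants are uniform over $\cU$. The positive constants $C,c$ may change from line to line, $L$ is large, and $\theta<1$ bounds the contraction of $g$ along $W^s$ and of $g^{-1}$ along $W^u$.

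In a conservative chart centered at $p$, write $x=(x^u,x^\perp)$ according to $E^u_p\oplus(E^c_p\oplus E^s_p)$. An \emph{unstable box} is a set $U=I\times I'$, where $I,I'$ are small centered open cubes of equal side. Put $\widehat U=I\times3I'$. If $U$ and $\cU$ are small, the leaf $W^u_g(x)$ of each $x\in\widehat U$ contains a graph over $I$ through $x$ with small slope, the \emph{plaque} of $x$. Plaques that meet $U$ stay in $I\times2I'$. Let $\sigma^u_g(x,v)$ be the point of the plaque with first coordinate $v\in I$. Stable boxes and $\sigma^s_g$ are defined in the same way, and the statements below have stable versions.

The next lemma is a variant of estimates in \cite{DW} and \cite[Section 4]{M}.

\begin{lema}\label{leaves}
Let $g,\bar g\in\cU$, $z=\sigma^u_g(x,v)$ and $\bar z=\sigma^u_{\bar g}(\bar x,v)$. If
\[
\dist(g^{-n}x,\bar g^{-n}\bar x)\le L^{-T}\quad\text{and}\quad\dist(g^{-n}z,\bar g^{-n}z)\le L^{-T}\qquad(0\le n\le T),
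\]
then $\dist(z,\bar z)\le C\theta^T$. In particular $\sigma^u_g(x,v)$ is H\"older in $(g,x,v)$, for the $C^0$ distance on $\cU$.
\end{lema}

\begin{proof}
Take $\theta$ close to $1$. By partial hyperbolicity there is a continuous $b\colon M\to(0,1]$ such that, in a ball of fixed radius around any point $q$, the inverse of any map in $\cU$ acts as follows. It multiplies lengths in unstable leaves by at most $\theta b(q)$. It sends pairs of points whose difference lies in a narrow cone around $E^c\oplus E^s$ to pairs of the same kind, multiplying their distance by at least $b(q)$.

Put $b_T=\prod_{n<T}b(g^{-n}x)$, so $L^{-T}\le\theta^Tb_T$ if $L$ is large. We may assume that $T$ is large. As the box is small, all the orbits involved stay in these balls around $g^{-n}x$ up to time $T$. The points $z,\bar z$ have the same first coordinate, so their difference is in the cone. Going through $g^{-T}z$, $g^{-T}x$ and $\bar g^{-T}\bar x$, we get
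\[
b_T\dist(z,\bar z)\le\dist(\bar g^{-T}z,\bar g^{-T}\bar z)\le2L^{-T}+C\theta^Tb_T.
\]
For the last assertion take $T\approx c\log(1/\delta)$, where $\delta=\dist(x,\bar x)+\dist_{C^0}(g,\bar g)$.
\end{proof}

We also use the absolute continuity of the strong foliations \cite{PS,BP}. The holonomy between two transversals $\{x^u=\text{const}\}$ has a Jacobian given by an infinite product, whose $n$-th factor is $1+O(e^{-cn})$ and is $CL^n$-Lipschitz in the two endpoints. Hence the change of variables
\begin{equation}\label{jac}
(x,v)\longmapsto(\sigma^u_g(x,v),x^u),
\end{equation}
which is its own inverse, has a Jacobian that is uniformly H\"older and bounded away from $0$ and $\infty$.

A \emph{pair of boxes} is an unstable box $U_0=I\times I'$ and a stable box $U_1=J\times J'$ with $g(\widehat U_0)\subset U_1$ for all $g\in\cU$. Shrinking $\cU$, we fix finitely many pairs such that the sets $U_0$ cover $M$. For $g,\bar g\in\cU$, the \emph{$(g,\bar g)$-path} with parameters $(x,v,w)\in U_0\times I\times J$ has nodes
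\[
x,\qquad z=\sigma^u_{\bar g}(x,v),\qquad z'=g(z),\qquad y=\sigma^s_{\bar g}(z',w).
\]
If $\bar g=g$ we call it a \emph{$g$-path}. By \eqref{jac}, the changes of variables
\begin{equation}\label{coord}
(x,v,w)\mapsto(z,x^u,w)\mapsto(z',x^u,w)\mapsto(y,x^u,(z')^s)
\end{equation}
are injective, with Jacobians bounded away from $0$ and $\infty$. In particular, almost every path has all its nodes in any given set of full volume.

\subsection{Invariance Principle}
We need only the measurable version.

\begin{inv}[Ledrappier \cite{L}; see also \cite{BGV,AV}]
Let $\Phi$ be an automorphism of a Lebesgue probability space $X$, and let $A\colon X\to GL(k,\R)$ have $\log\|A^{\pm1}\|$ integrable. Let $\mathcal F$ be a sub-$\sigma$-algebra such that $\Phi^{-1}\mathcal F\subset\mathcal F$, the iterates of $\mathcal F$ generate, and $A$ is $\mathcal F$-measurable. Suppose that the extremal Lyapunov exponents of $A$ coincide almost everywhere. Then every measurable family of probabilities $m_x$ on $\mathbb P(\R^k)$ with $A(x)_*m_x=m_{\Phi(x)}$ is $\mathcal F$-measurable, modulo a null set.
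\end{inv}

\subsection{Strategy of the proof}
A multiple exponent produces a measurable function on a frame bundle that has null level sets and is constant along $su$-paths (Sections 3 and 6). Such a function cannot exist if averaging along paths is a compact operator. We prove this compactness for almost every member of a random family $f_t$ (Sections 4 and 5).

The model is the Alon--Roichman theorem: averaging over $n$ random elements of a finite group is close to uniform averaging once $n$ is much larger than the logarithm of the order of the group. At resolution $1/N$ the frame bundle looks like a set with $N^{O(1)}$ points, so we need somewhat more than $\log N$ independent moves. They are supplied by independent perturbations in a cluster of tiny cubes crossed by the path. Most paths do not return to that cluster for a time much longer than $\log N$. At the given resolution, these paths feel the perturbation only once.

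\section{Derivative Cocycle}

\subsection{Holonomies}
Embed $M$ in a Euclidean space, so that vectors at different points can be subtracted. No bunching is needed to define holonomies on a single Oseledets space; compare \cite{R,V}.

\begin{prop}\label{hol}
Let $g\in\cU$ and let $x$ and $y\in W^s(x)$ be regular. Then $x$ and $y$ have the same exponents with the same multiplicities. For each exponent $\lambda$ there is a linear isomorphism $H^s_{x,y}\colon E^{\le\lambda}_x/E^{<\lambda}_x\to E^{\le\lambda}_y/E^{<\lambda}_y$ such that $H^s_{x,y}[\xi]=[\xi']$ if and only if
\begin{equation}\label{asym}
\limsup_{n\to+\infty}\frac1n\log|Dg^n\xi-Dg^n\xi'|<\lambda.
\end{equation}
Moreover:
\begin{enumerate}[label=\emph{(\alph*)}]
\item $H^s_{y,z}H^s_{x,y}=H^s_{x,z}$ and $Dg\,H^s_{x,y}=H^s_{gx,gy}Dg$;
\item in the quotient norms, $\|(H^s_{x,y})^{\pm1}\|\le C(x)$ for all regular $y\in W^s_{loc}(x)$;
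\item if $*=\omega$ and $\lambda=0$, then $H^s_{x,y}$ is symplectic.
\end{enumerate}
\end{prop}

\begin{proof}
After iterating we may suppose $y\in W^s_{loc}(x)$. Constants in this proof depend on $x$ but not on $y$. Identify $T_{g^ny}M$ with $T_{g^nx}M$ by parallel transport. The derivatives along the two orbits become $a_n$ and $a_n+e_n$, with $\|e_n\|\le C\theta^n$. Choose $\lambda_1<\lambda$ larger than $\lambda+\log\theta$ and than all exponents of $x$ below $\lambda$. Let $\mathcal L$ be the space of sequences $(u_n)_{n\ge n_0}$ with finite norm $\sup e^{-\lambda_1n}|u_n|$. The equation $u_{n+1}=a_nu_n+b_n$ is solved by
\[
(\Gamma b)_n=\sum_{n_0\le i<n}Dg^{n-i-1}\pi_{<\lambda}b_i-\sum_{i\ge n}Dg^{n-i-1}\pi_{\ge\lambda}b_i.
\]
Fix a small $\epsilon>0$. By \eqref{reg}, if $|b_i|\le e^{(\lambda_1-\epsilon)i}$ then $\|\Gamma b\|_{\mathcal L}\le C$, independently of $n_0$. So for $n_0=n_0(x)$ large, $u\mapsto\Gamma(eu)$ has norm at most $1/2$ on $\mathcal L$.

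Let $\xi\in E^{\le\lambda}_x$ and $\xi_n=Dg^n\xi$. The equation $u=\Gamma(e(u+\xi))$ has a unique solution, with $\|u\|_{\mathcal L}\le C|\xi|$. Then $\xi_n+u_n$ is the orbit of a vector $\xi'\in T_yM$, depending linearly on $\xi$, and
\begin{equation}\label{track}
|\xi'|\le C|\xi|,\qquad|Dg^n\xi-Dg^n\xi'|\le Ce^{\lambda_1n}|\xi|\quad(n\ge0).
\end{equation}
Thus $\xi'\in E^{\le\lambda}_y$, and $\xi'\in E^{<\lambda}_y$ exactly when $\xi\in E^{<\lambda}_x$. We obtain an injective map between the quotients, characterized by \eqref{asym}. This holds for every exponent of $x$, and the multiplicities add up to $d$. Hence the spectra agree and the map is bijective. Property (a) follows from \eqref{asym}. So does (c), since $Dg$ preserves $\omega$ and the vectors grow subexponentially.

The bound on $H^s_{x,y}$ is in \eqref{track}. For the inverse, let $\zeta\in E^{<\lambda}_y$. Its orbit $(\zeta_n)$ belongs to $\mathcal L$, and $\zeta-\Gamma(e\zeta)$ is the orbit of $\pi_{<\lambda}\zeta_{n_0}$ under the matrices $a_n$. Therefore $|Dg^n\zeta|\le Ce^{\lambda_1n}|\zeta|$. Now take a unit vector $\xi\in E^{\le\lambda}_x$ orthogonal to $E^{<\lambda}_x$, and let $\zeta$ be the point of $E^{<\lambda}_y$ nearest to $\xi'$. Then
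\[
ce^{(\lambda-\epsilon)n}\le|Dg^n\xi|\le Ce^{\lambda_1n}+L^n|\xi'-\zeta|.
\]
Fixing a large $n$ gives $|\xi'-\zeta|\ge c$.
\end{proof}

Applying this to $g^{-1}$ gives unstable holonomies $H^u_{x,y}$ on $E^{\ge\lambda}/E^{>\lambda}$.

\subsection{Frames}\label{frames}
A regular point has \emph{type} $(l,k)$ if it has an exponent $\lambda$ with $\dim E^{>\lambda}=l$ and $\dim E^\lambda=k$. When $*=\omega$ we also require $\lambda\ge0$. Fix a type and write $\R^d=V_1\oplus V_2\oplus V_3$, using the first $l$, the next $k$ and the remaining basis vectors. At a point of this type, in a conservative chart, some element of $\G$ carries this splitting to $E^{>\lambda}\oplus E^\lambda\oplus E^{<\lambda}$. For $*=\omega$ this holds because $E^\lambda$ and $E^{\lambda'}$ are $\omega$-orthogonal unless $\lambda+\lambda'=0$. The elements of $\G$ that preserve the splitting induce on $V_2$ the group
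\[
G=Sp(k,\R)\ \text{ if $*=\omega$ and $2l+k=d$},\qquad G=GL(k,\R)\ \text{ otherwise}.
\]

Let $\Omega$ be the open set of $\Xi\in\G$ such that $\Xi V_1$ is transverse to $V_2\oplus V_3$ and $\Xi(V_1\oplus V_2)$ is transverse to $V_3$. For $\Xi\in\Omega$ and $\xi\in V_2$, the affine space $\Xi(\xi+V_1)$ meets $V_2\oplus V_3$ in one point. Call its $V_2$-component $\varpi(\Xi)\xi$. The linear map $\varpi(\Xi)$ is invertible. When $G=Sp(k,\R)$ it is symplectic, since $V_1$ and $V_3$ are then isotropic and orthogonal to $V_2$. If $A\in\G$ preserves the splitting, then $\varpi(A\Xi)=(A|V_2)\,\varpi(\Xi)$. Hence $\varpi\colon\Omega\to G$ \emph{is a submersion}.

A \emph{forward frame} is a flag $W\subset V$ together with an isomorphism $V_2\to V/W$, belonging to the $\G$-orbit of the standard one, $(V_3\subset V_2\oplus V_3,\mathrm{id})$. \emph{Backward frames} are defined from $(V_1\subset V_1\oplus V_2,\mathrm{id})$. In both cases the maps $\G\to\{\text{frames}\}\to\{\text{flags}\}$ are smooth fibrations. Fix Borel sections of them that are Lipschitz on each of countably many pieces.

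Fix a pair of boxes and consider regular points of the given type. The sections assign to $y\in\widehat U_1$ a forward frame $\mathsf e^+(y)$ on the flag $E^{<\lambda}_y\subset E^{\le\lambda}_y$. They assign to $x\in\widehat U_0$ a backward frame $\mathsf e^-(x)$ on $E^{>\lambda}_x\subset E^{\ge\lambda}_x$. For $z'$ in the plaque of $y$ and $z$ in the plaque of $x$, they also give matrices
\[
\sQ^\star(g,z',y)\in\G,\qquad\sP^\star(g,x,z)\in\G,
\]
which send the standard frames to $H^s_{y,z'}\mathsf e^+(y)$ and $H^u_{x,z}\mathsf e^-(x)$, respectively.

Take a $g$-path whose nodes are regular of this type, and set $\Xi=(\sQ^\star)^{-1}Dg(z)\,\sP^\star$. Since $Dg(z)$ respects the Oseledets splittings, $\Xi\in\Omega$. For $\xi\in V_2$, the space $Dg(z)\sP^\star(\xi+V_1)$ meets $E^{\le\lambda}_{z'}$ at the vector $Dg(z)H^u_{x,z}\mathsf e^-(x)\xi\in E^\lambda_{z'}$. Therefore
\begin{equation}\label{transport}
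\mathsf e^+(y)\,\varpi(\Xi)=H^s_{z',y}\,Dg(z)\,H^u_{x,z}\,\mathsf e^-(x).
\end{equation}

\subsection{Dependence on the diffeomorphism}
The matrices $\sP^\star$ and $\sQ^\star$ are only measurable, and are not defined everywhere. We replace them by countably many H\"older functions. Let $\mathbf j_g(x)=(x,Dg(x)\circ\mathrm{pr}_x)$, where $\mathrm{pr}_x$ is the orthogonal projection of the ambient space onto $T_xM$. Define a pseudo-distance on $\cU\times M\times M$ by
\[
\mathsf d^+\big((g,x,y),(\bar g,\bar x,\bar y)\big)=\sum_{n\ge0}2^{-n}\Big(|\mathbf j_g(g^nx)-\mathbf j_{\bar g}(\bar g^n\bar x)|+|\mathbf j_g(g^ny)-\mathbf j_{\bar g}(\bar g^n\bar y)|\Big).
\]
Define $\mathsf d^-$ in the same way using $g^{-1}$ and $\bar g^{-1}$.

\begin{defn}
A \emph{forward rule} is a map $\sQ\colon\cU\times M\times M\to\G$ that has relatively compact image and is H\"older for $\mathsf d^+$. \emph{Backward rules} $\sP$ are defined using $\mathsf d^-$.
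\end{defn}

A rule is H\"older in $(x,y)$, uniformly in $g$, because the $n$-th term of $\mathsf d^\pm$ is at most $C2^{-n}\min\{1,L^n\delta\}$ when the points move by $\delta$.

\begin{prop}\label{rules}
For each pair of boxes and each type there are countably many forward rules such that, at every triple where $\sQ^\star$ is defined, it agrees with one of them. The same holds for $\sP^\star$ and backward rules.
\end{prop}

\begin{proof}
We follow Brin's argument for the H\"older continuity of invariant distributions \cite{Br}. For a triple $(g,z',y)$, let $A_n$ and $A_n'$ be the derivatives of $g^n$ at $z'$ and $y$, viewed through the chart as maps from $\R^d$ to the ambient space. Let $W\subset V$ and $W'\subset V'$ be the flags $E^{<\lambda}\subset E^{\le\lambda}$ at these points. Let $\Pi$ be the orthogonal projection onto $V'\cap(W')^\perp$. Let $H=H\Pi$ be the matrix with values in $V\cap W^\perp$ that represents $H^s_{y,z'}$.

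By \eqref{reg} and \eqref{track}, there are an integer $C$ and rationals $\lambda_1<\lambda_2<\lambda<\lambda_3<\lambda_4$ such that, for all $n\ge0$ and $\xi\in\R^d$,
\begin{gather*}
\|A_n|W\|\le Ce^{\lambda_1n},\qquad\dist(\xi,W)\le Ce^{-\lambda_2n}|A_n\xi|,\\
\|A_n|V\|\le Ce^{\lambda_3n},\qquad\dist(\xi,V)\le Ce^{-\lambda_4n}|A_n\xi|,
\end{gather*}
the same holds at $y$, and $\|H\|\le C$, $\|A_nH-A'_n\Pi\|\le Ce^{\lambda_1n}$. Call the set of triples with given $C,\lambda_1,\dots,\lambda_4$ a \emph{block}. There are countably many blocks. Constants now depend on the block.

Take two triples in a block at pseudo-distance $\delta$, marking the second with bars. Then $\|A_n-\bar A_n\|+\|A'_n-\bar A'_n\|\le CL^n\delta$. For a unit vector $\xi\in W$,
\[
\dist(\xi,\bar W)\le Ce^{-\lambda_2n}|\bar A_n\xi|\le Ce^{-\lambda_2n}(e^{\lambda_1n}+L^n\delta).
\]
Choosing $n$ with $L^n\delta\approx e^{\lambda_1n}$ bounds this by $C\delta^\beta$ for some $\beta>0$. In the same way $V$, $W'$, $V'$, and hence $\Pi$, are H\"older on the block. It follows that
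\[
\|\bar A_n(H-\bar H)\|\le C(e^{\lambda_1n}+L^n\delta^\beta).
\]
So for $|\xi|\le1$, the vector $(H-\bar H)\xi$ is within $C\delta^{\beta'}$ of $\bar W$ for some $\beta'>0$. It is also within $C\delta^\beta$ of $\bar W^\perp$. Thus $H$ is H\"older on the block.

The matrix $\sQ^\star$ is obtained from the flags and $H$ through the chosen sections. So its domain splits into countably many sets, on each of which it is H\"older and takes values in a small coordinate cube of $\G$. On such a set, extend each coordinate to $\cU\times M\times M$ by McShane's formula $\inf_q\big(\phi(q)+C\,\mathsf d^+(\cdot,q)^\beta\big)$, and truncate so as to remain in the cube. The case of $\sP^\star$ is symmetric.
\end{proof}

Note that the rules are chosen once for all $g\in\cU$.

\section{Perturbation}

For each large integer $j$ we use the scales
\[
R_j=2^{-j},\qquad\rho_j=2^{-j^2},\qquad a_j=2^{-j^3},\qquad N_j=2^{j^4},\qquad T_j=j^5.
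\]
They are the size of a cluster, the size of a cube, the amplitude of the perturbation, a frequency and a time.

\subsection{Elementary perturbations}
Let $\mathfrak a$ be the Lie algebra of $\G\ltimes\R^d$, regarded as a space of affine vector fields. Let $B$ be an open cube of side $\rho_j$ in a conservative chart, and $B^{(i)}$ the concentric open cube of side $(1-iR_j)\rho_j$. For $\tau\in\mathfrak a$ with $|\tau|\le1$, the field $a_j\tau$ has a polynomial Hamiltonian if $*=\omega$, and a polynomial $(d-2)$-form as potential if $*=\mu$. Choose it linearly in $\tau$ and multiply it by a bump function supported in $B$ and equal to $1$ on $B^{(1)}$. Let $h_{B,\tau}$ be the time-one map of the resulting field. It is conservative and supported in $B$, $h_{B,0}=\mathrm{id}$, and
\begin{equation}\label{elem}
h_{B,\tau}=\exp(a_j\tau)\ \text{ on }B^{(2)},\qquad\|h_{B,\tau}-\mathrm{id}\|_{C^n}\le C_n\,a_j(R_j\rho_j)^{-n-1}.
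\end{equation}

\subsection{Choice of the perturbation}
Divide $M$ by finitely many smooth hypersurfaces into finitely many open sets, each relatively compact in a conservative chart. Let $\mathcal B_j$ be the family of cubes of the $\rho_j$-grids of these charts that lie in the corresponding open sets. They are disjoint, and the cubes $B^{(3)}$ cover $M$ except for a set of volume at most $CR_j$. Partition $\mathcal B_j$ into at most $CR_j^{-d}$ \emph{clusters}, each contained in a ball of radius $CR_j$.

Let $t=(\tau_B)$, for $B\in\mathcal B_j$ and $j\ge j_0$, be independent random elements of $\mathfrak a$ with a common smooth density supported in the unit ball. Let $h_j$ be the product of the maps $h_{B,\tau_B}$, $B\in\mathcal B_j$, and define
\[
f_t=f\circ h_{j_0}\circ h_{j_0+1}\circ\cdots.
\]
By \eqref{elem} the infinite composition of the $h_j$ converges in $C^\infty$, and it tends to the identity as $j_0\to\infty$, uniformly in $t$. We take $j_0$ so large that every $f_t$ lies in $\cU$ and in a prescribed $C^r$ neighborhood of $f$.

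Fix a large $j$ and write $f_t=F\circ h_j\circ F'$, where $F$ and $F'$ do not involve the parameters of scale $j$. The map $F'$ is $a_j^{1/2}$-close to the identity in $C^0$. Changing the parameters of scale $j$ moves $f_t$ by at most $a_j^{1/2}$ in $C^0$. Fix also a pair of boxes.

\begin{lema}\label{jets}
Let $B\in\mathcal B_j$ and $z\in\widehat U_0$ with $F'(z)\in B^{(2)}$. Fix all parameters except $\tau_B$. Then the law of $(f_t(z),Df_t(z))$ has a density with respect to the product of Lebesgue and Haar measures. This density is supported in a bounded part of $U_1\times\G$ and has Lipschitz norm at most $a_j^{-C}$.
\end{lema}

\begin{proof}
The law of $\alpha=\exp(a_j\tau_B)$ has such a density on $\G\ltimes\R^d$. With $q=F'(z)$, the map $\alpha\mapsto(\alpha(q),D\alpha\,DF'(z))$ is a diffeomorphism onto $\R^d\times\G$ that takes Haar measure to the product measure. The map $(q,A)\mapsto(F(q),DF(q)A)$ preserves the product measure, because $F$ is conservative. Both maps are uniformly bi-Lipschitz on the bounded sets involved, because $F$ and $F'$ are bounded in $C^2$.
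\end{proof}

\subsection{Control of the $su$-paths}
Fix a backward rule $\sP$ and a forward rule $\sQ$. To a $(g,\bar g)$-path we attach the matrix
\[
\Xi=\sQ(\bar g,z',y)^{-1}\,Dg(z)\,\sP(\bar g,x,z).
\]
Let $g=f_t$. Let $g_0$ be obtained from $g$ by setting all the parameters of scale $j$ to zero. For a cluster $\cC$, let $g_\cC$ be obtained by setting only those of $\cC$ to zero. For $B\in\mathcal B_j$ put
\[
D_B=\{(x,v)\in U_0\times I:\ \sigma^u_{g_0}(x,v)\in B^{(3)}\}.
\]
These sets are disjoint and do not depend on the parameters of scale $j$. Since $a_j^c\ll R_j\rho_j$, Lemma \ref{leaves} shows that
\begin{equation}\label{core}
\sigma^u_g(x,v),\ \sigma^u_{g_\cC}(x,v)\in B\cap(F')^{-1}(B^{(2)})\qquad\text{for }(x,v)\in D_B.
\end{equation}
For $(x,v)\in D_B$ and $B\in\cC$, the \emph{frozen path} with parameters $(x,v,w)$ is the $(g,g_\cC)$-path. We write $\tilde z,\tilde z',\tilde y,\tilde\Xi$ for its data and $z,z',y,\Xi$ for those of the $g$-path. By \eqref{core}, \emph{among the parameters of $\cC$, the frozen path depends only on $\tau_B$}.

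\begin{prop}\label{freeze}
For every $t$, outside a set of $(x,v,w)$ of measure at most $CT_jR_j$, the frozen path is defined and
\[
\dist(y,\tilde y)+\|\Xi-\tilde\Xi\|\le Ce^{-cT_j}.
\]
The constants depend on the rules but not on $t$ or $j$.
\end{prop}

\begin{proof}
By \eqref{jac}, the complement of $\bigcup D_B$ has measure at most $CR_j$. For $(x,v)\in D_B$ and $B\in\cC$, the maps $g$ and $g_\cC$ agree outside a compact subset of the open ball of radius $\delta=CR_j$ around $z$. Call the $g$-path \emph{recurrent} if this ball contains one of the points
\[
g^{-n}x,\ g^{-n}z\quad(1\le n\le T_j),\qquad g^nz',\ g^ny\quad(0\le n\le T_j).
\]

Fix $n$ and $x$. The condition $\dist(g^{-n}x,z)<\delta$ confines $v=z^u$ to a set of diameter $C\delta$. So does the condition $\dist(g^{-n}z,z)<\delta$. Indeed, leaf distance and ambient distance nearly agree on small pieces of leaves, so two points $z_1,z_2$ of the plaque that satisfy it obey
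\[
\dist(z_1,z_2)\le2\delta+\theta^{1/2}\dist(z_1,z_2).
\]
For the other two conditions use the last coordinates in \eqref{coord} and fix $y$. Then $z$ moves in the preimage of a stable plaque, which is contracted by $g^{n+1}$. The same argument confines $(z')^s$ to a set of diameter $C\delta$. Hence the recurrent paths have measure at most $CT_j\delta$.

Suppose the path is not recurrent. The backward orbits of $x$ and $z$, and the forward orbits of $z'$ and $y$, are the same for $g$ and $g_\cC$ up to time $T_j$, together with the derivatives along them. Lemma \ref{leaves} gives $\dist(z,\tilde z)\le C\theta^{T_j}$. The same bound follows for $\dist(z',\tilde z')$ and $\|Dg(z)-Dg(\tilde z)\|$. The stable version of the lemma gives $\dist(y,\sigma^s_{g_\cC}(z',w))\le C\theta^{T_j}$. By H\"older continuity of $\sigma^s_{g_\cC}$, we get $\dist(y,\tilde y)\le Ce^{-cT_j}$. Finally,
\[
\mathsf d^-\big((g,x,z),(g_\cC,x,z)\big)+\mathsf d^+\big((g,z',y),(g_\cC,z',y)\big)\le C2^{-T_j}.
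\]
Since the rules are H\"older for $\mathsf d^\pm$, and also in the points, the bound on $\Xi-\tilde\Xi$ follows.
\end{proof}

\section{Averaging along $su$-paths}

In this section we fix a pair of boxes, rules $\sP$ and $\sQ$, a Lie group $G$ with a left Haar measure, and a smooth submersion $\varpi$ from an open set $\Omega\subset\G$ to $G$. The group may be trivial. Constants depend on these data. The following statement takes the place of accessibility.

\begin{prop}\label{key}
For almost every $t$ the following holds. Let $\Psi_0$ and $\Psi_1$ be Borel maps from $U_0\times G$ and $\widehat U_1\times G$ to a standard Borel space, and suppose that every level set of $\Psi_1$ is null. Then the set of $(x,v,w,\gamma)\in U_0\times I\times J\times G$ whose $f_t$-path satisfies
\begin{equation}\label{coin}
\Xi\in\Omega\quad\text{and}\quad\Psi_0(x,\gamma)=\Psi_1(y,\varpi(\Xi)\gamma)
\end{equation}
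is null.
\end{prop}

\subsection{The operator}
Choose $\zeta\in C_c^\infty(J)$ and $\chi\in C_c^\infty(\Omega)$ with values in $[0,1]$, and a compact set $K\subset G$, such that $\varpi(\supp\chi)K$ lies in a relatively compact open coordinate cube $O\subset G$. Countably many sets $\{\zeta>0\}\times\{\chi>0\}\times K$ of this kind cover $J\times\Omega\times G$, so it suffices to treat one. Using coordinates, regard $\widehat U_1\times O$ as an open subset of a torus $\mathbb T^D$. For a function $\phi$ on $\mathbb T^D$ and $(x,\gamma)\in U_0\times K$, define
\[
\cA\phi(x,\gamma)=\int_{I\times J}\zeta(w)\,\chi(\Xi)\,\phi\big(y,\varpi(\Xi)\gamma\big)\,dv\,dw,
\]
using $f_t$-paths. By \eqref{coord} and the invariance of Haar measure, $\cA$ is bounded on $L^1$ and on $L^\infty$, uniformly in $t$.

Let $S_N$ be convolution with the Fej\'er kernel of order $N$ on $\mathbb T^D$. It is a self-adjoint contraction whose range consists of trigonometric polynomials of degree at most $N$ in each variable. For $0<\beta<1$,
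\begin{equation}\label{fejer}
\operatorname{Lip}(S_N\phi)\le CN\|\phi\|_\infty,\qquad\|S_N\phi-\phi\|_\infty\le CN^{-\beta}\|\phi\|_{C^\beta}.
\end{equation}
Put $\Delta_j=S_{N_{j+1}}-S_{N_j}$, and write $\|\cdot\|_{p\to q}$ for the operator norm from $L^p$ to $L^q$.

Fix a large $j$. For $B\in\mathcal B_j$, let $\cA_B$ be defined like $\cA$, but using frozen paths and integrating only over $(x,v)\in D_B$. Proposition \ref{freeze} and \eqref{fejer} give, for every $t$,
\begin{equation}\label{step1}
\Big\|\Big(\cA-\sum_B\cA_B\Big)\Delta_j\Big\|_{\infty\to1}\le C\big(T_jR_j+N_{j+1}e^{-cT_j}\big).
\end{equation}
For $B$ in a cluster $\cC$, let $\overline{\cA}_B$ be the average of $\cA_B$ over $\tau_B$. Given all the parameters outside $\cC$, the operators $\cA_B$, $B\in\cC$, are \emph{independent}, with means $\overline{\cA}_B$.

\subsection{Concentration}
We use the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tr}. For finitely many $d_1\times d_2$ matrices $X_i$ and independent symmetric signs $\epsilon_i$,
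\begin{equation}\label{khin}
\E\Big\|\sum\epsilon_iX_i\Big\|\le\sqrt{2\log(d_1+d_2)}\,\max\Big\{\Big\|\sum X_i^*X_i\Big\|,\Big\|\sum X_iX_i^*\Big\|\Big\}^{1/2}.
\end{equation}

\begin{lema}\label{conc}
For each cluster $\cC$,
\[
\E\Big\|\sum_{B\in\cC}(\cA_B-\overline{\cA}_B)\Delta_j\Big\|_{2\to2}\le Cj^2\rho_j^{1/2}.
\]
\end{lema}

\begin{proof}
First fix all the parameters. The operators $\cA_B$ are positive. Put $p_B=\cA_B1$ and $q_B=\cA_B^*1$. We claim that
\begin{equation}\label{schur}
p_B\le C\rho_j,\qquad q_B\le C\rho_j,\qquad\sum_{B\in\cC}p_B\le C,\qquad\sum_{B\in\cC}q_B\le C.
\end{equation}
By \eqref{core}, $\tilde z\in B$ on $D_B$. So $v=\tilde z^u$ is confined to a set of diameter $C\rho_j$. Together with the disjointness of the $D_B$, this gives the bounds on $p_B$.

For $q_B$, apply \eqref{coord} to the pair $(g,g_\cC)$, which is the same for all $B\in\cC$, and use the invariance of Haar measure. At a point over $y$, the function $q_B$ is at most $C$ times the measure of the set of $(x^u,(z')^s)$ for which the path with coordinates $(y,x^u,(z')^s)$ has $(x,v)\in D_B$. These sets are disjoint. In each of them $z'\in g(B)$, which has diameter at most $C\rho_j$. This proves \eqref{schur}.

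By Cauchy--Schwarz, $|\cA_B\phi|^2\le p_B\,\cA_B|\phi|^2$. Therefore
\[
\sum_{B\in\cC}\|\cA_B\phi\|_2^2\le C\rho_j\int\sum_{B\in\cC}q_B\,|\phi|^2\le C\rho_j\|\phi\|_2^2,
\]
and the same holds for the adjoints. So for $X_B=\cA_B\Delta_j$, the maximum in \eqref{khin} is at most $C\rho_j$. The $X_B$ vanish on the orthogonal complement of a space of dimension $d_1\le(2N_{j+1}+1)^D$. Their ranges span a space of dimension $d_2\le C\rho_j^{-d}d_1$. Hence $\log(d_1+d_2)\le Cj^4$, and $\E_\epsilon\|\sum\epsilon_BX_B\|\le Cj^2\rho_j^{1/2}$ for all values of the parameters.

Now condition on the parameters outside $\cC$. By independence, the symmetrization inequality
\[
\E\Big\|\sum(X_B-\E X_B)\Big\|\le2\,\E\Big\|\sum\epsilon_BX_B\Big\|
\]
applies, and the lemma follows.
\end{proof}

\subsection{Smoothing of the mean}

\begin{lema}\label{mean}
For every $t$, $\big\|\sum_{B\in\mathcal B_j}\overline{\cA}_B\Delta_j\big\|_{\infty\to\infty}\le Ca_j^{-C}N_j^{-c}$.
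\end{lema}

\begin{proof}
Fix $B\in\cC$, $(x,v)\in D_B$, $\gamma\in K$ and all parameters except $\tau_B$. Then $g_\cC$, $\tilde z$ and $P=\sP(g_\cC,x,\tilde z)$ are fixed. By \eqref{core} and Lemma \ref{jets}, the pair $(\tilde z',Dg(\tilde z))$ has a density $q$ with Lipschitz norm at most $a_j^{-C}$.

Change variables from $(\tilde z',w)$ to $(y,w')=(\tilde y,(\tilde z')^s)$, with Jacobian $\mathcal J$ as in \eqref{jac}. Then change from $Dg(\tilde z)$ to $\Xi=\tilde\Xi$, which preserves Haar measure since $\G$ is unimodular. This gives
\[
\E_{\tau_B}\int_J\zeta(w)\chi(\tilde\Xi)\phi(\tilde y,\varpi(\tilde\Xi)\gamma)\,dw=\int_{\widehat U_1\times J\times\Omega}\phi(y,\varpi(\Xi)\gamma)\,\kappa(y,w',\Xi)\,dy\,dw'\,d\Xi,
\]
where, with $z'=\sigma^s_{g_\cC}(y,w')$,
\[
\kappa(y,w',\Xi)=\zeta(y^s)\,\chi(\Xi)\,\mathcal J(y,w')\,q\big(z',\sQ(g_\cC,z',y)\,\Xi\,P^{-1}\big).
\]
The functions $\sigma^s_{g_\cC}$, $\mathcal J$ and $\sQ$ are uniformly H\"older. So $\|\kappa\|_{C^\beta}\le Ca_j^{-C}$ for a fixed $\beta\in(0,1)$. Also, $\kappa$ vanishes unless $y\in\supp\zeta\times2J'$ and $\Xi\in\supp\chi$.

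Integrate over $w'$ and along the fibers of the submersion $\Xi\mapsto\varpi(\Xi)\gamma$. The right-hand side becomes $\int\phi\,\kappa'$, where $\kappa'$ is a function on $\mathbb T^D$ with $\|\kappa'\|_{C^\beta}\le Ca_j^{-C}$. Replacing $\phi$ by $\Delta_j\phi$ and using \eqref{fejer}, we obtain
\[
\Big|\int(\Delta_j\phi)\,\kappa'\Big|=\Big|\int\phi\,\Delta_j\kappa'\Big|\le Ca_j^{-C}N_j^{-\beta}\|\phi\|_\infty.
\]
It remains to integrate in $v$ and sum over the disjoint sets $D_B$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Combine \eqref{step1}, Lemma \ref{conc} summed over the clusters, and Lemma \ref{mean}:
\begin{align*}
\E\|\cA\Delta_j\|_{\infty\to1}&\le C\big(T_jR_j+N_{j+1}e^{-cT_j}+R_j^{-d}j^2\rho_j^{1/2}+a_j^{-C}N_j^{-c}\big)\\
&=C\big(j^52^{-j}+2^{(j+1)^4}e^{-cj^5}+j^22^{dj-j^2/2}+2^{Cj^3-cj^4}\big).
\end{align*}
This is summable in $j$. Hence $\sum_j\|\cA\Delta_j\|_{\infty\to1}<\infty$ for almost every $t$. Fix such a $t$; the choice does not involve $\Psi_0$ or $\Psi_1$. Since $S_N\phi\to\phi$ in $L^1$ and $\cA$ is bounded on $L^1$,
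\begin{equation}\label{compact}
\|\cA-\cA S_{N_j}\|_{\infty\to1}\le\sum_{i\ge j}\|\cA\Delta_i\|_{\infty\to1}\longrightarrow0.
\end{equation}

We may take $\Psi_0$ and $\Psi_1$ real-valued, and extend $\Psi_1$ from $\widehat U_1\times O$ to $\mathbb T^D$ with null level sets. Let $\nu$ be the measure of the set \eqref{coin}, restricted to $\gamma\in K$ and weighted by $\zeta(w)\chi(\Xi)$. By dominated convergence,
\[
\nu=\lim_{S\to\infty}\frac1{2S}\int_{-S}^S\int_{U_0\times K}e^{-is\Psi_0}\,\cA(e^{is\Psi_1})\,dx\,d\gamma\,ds.
\]
So for every $j$,
\[
\nu\le\|\cA-\cA S_{N_j}\|_{\infty\to1}+C\limsup_{S\to\infty}\frac1{2S}\int_{-S}^S\|S_{N_j}e^{is\Psi_1}\|_1\,ds.
\]
As a function of $s$, each Fourier coefficient of $e^{is\Psi_1}$ is the Fourier transform of a finite complex measure on $\R$ without atoms. By Wiener's lemma its mean square over $[-S,S]$ tends to zero. Only finitely many coefficients enter $S_{N_j}$, so the last term vanishes. By \eqref{compact}, $\nu=0$.\qed

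\section{Disintegration}

Let $g\in\cU$, fix a type $(l,k)$, and let $Z$ be the set of regular points of that type. It is invariant. By Proposition \ref{hol} it contains every regular point in the strong leaves of its points. We write $\lambda=\lambda(x)$ for the exponent singled out by the type.

\begin{prop}\label{states}
There are a measurable family of probabilities $m_x$ on $\mathbb P(E^\lambda_x)$ and a subset $Z'\subset Z$ of full measure such that, for $x,y\in Z'$:
\begin{enumerate}[label=\emph{(\alph*)}]
\item $Dg(x)_*m_x=m_{gx}$;
\item $(H^s_{x,y})_*m_x=m_y$ if $y\in W^s(x)$, and $(H^u_{x,y})_*m_x=m_y$ if $y\in W^u(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
A measurable cocycle of homeomorphisms of a compact space has an invariant measure over any invariant base measure \cite[Section 1.5]{Ar}. This gives a family satisfying (a). We prove that every such family satisfies the stable part of (b). The unstable part follows by considering $g^{-1}$.

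Take a finite partition $\mathcal P$ of $M$ into small sets with piecewise smooth boundaries. As in \cite{LS}, let
\[
\eta(x)=\{y\in W^s_{loc}(x):\ g^ny\in\mathcal P(g^nx)\text{ for all }n\ge0\}.
\]
This is a measurable partition with $g(\eta(x))\subset\eta(gx)$. By the Borel--Cantelli lemma, $\eta(x)$ contains a neighborhood of $x$ in $W^s(x)$ for almost every $x$.

Restrict $\eta$ to $Z$. Choose measurably a point $\pi(x)\in\eta(x)$, depending only on the atom, and an orthonormal basis of $E^{\le\lambda}/E^{<\lambda}$ at $\pi(x)$. Transport the basis to $x$ by $H^s_{\pi(x),x}$. Let $\Lambda_n$ be the union of the atoms on which $\|(H^s_{\pi(x),x})^{\pm1}\|\le n$ almost everywhere. By Proposition \ref{hol}(b), the sets $\Lambda_n$ exhaust $Z$ up to a null set.

Let $\Phi$ be the first return map to a set $\Lambda_n$ of positive measure. Since $\Lambda_n$ is a union of atoms, the return time is constant on atoms and $\Phi(\eta(x))\subset\eta(\Phi x)$. Let $\mathcal F$ be the $\sigma$-algebra of unions of atoms. Then $\Phi^{-1}\mathcal F\subset\mathcal F$, and the iterates of $\mathcal F$ generate, because $\Phi$ contracts atoms.

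Let $A(x)$ be the matrix of $D\Phi(x)$ on $E^{\le\lambda}/E^{<\lambda}$ in the chosen bases. It is constant on atoms by Proposition \ref{hol}(a). The functions $\log\|A^{\pm1}\|$ are bounded by a multiple of the return time, so they are integrable. All the Lyapunov exponents of $A$ at a given point are equal. By the Invariance Principle, $m_x$ is almost everywhere constant on atoms when read in these bases.

Thus there is an invariant set of full measure in $Z$ on which $(H^s_{x,y})_*m_x=m_y$ whenever $y\in\eta(x)$. By Poincar\'e recurrence, for almost every $x$ the atoms $\eta(g^ix)$ contain a leaf ball of fixed radius around $g^ix$ for infinitely many $i>0$. Every $y\in W^s(x)$ then satisfies $g^iy\in\eta(g^ix)$ for some $i$. We conclude using (a) and Proposition \ref{hol}(a).
\end{proof}

\section{Proof of the Theorems}

\subsection{Proof of Theorem B}
Take the family $f_t$ of Section 4 inside a prescribed $C^r$ neighborhood of $f$. For each pair of boxes, apply Proposition \ref{key} to the following data:
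\begin{enumerate}[label=(\roman*)]
\item for each type, the submersion $\varpi\colon\Omega\to G$ of Section \ref{frames} and each pair of rules from Proposition \ref{rules};
\item the trivial group, $\Omega=\G$ and constant rules.
\end{enumerate}
These are countably many data, chosen independently of $t$. So almost every $t$ satisfies the conclusion for all of them. Fix such a $t$ and let $g=f_t$.

\emph{Proof of (a).} Suppose that $g$ has a multiple exponent on a set of positive volume. Then for some type $(l,k)$ with $k\ge2$, the set $Z$ of Section 6 has positive volume. When $*=\omega$, this uses that $\lambda$ and $-\lambda$ have the same multiplicity. Choose a pair of boxes with $\mu(Z\cap U_0)>0$. By \eqref{coord}, the $g$-paths with $z\in Z$ have positive measure. Almost all of them have four regular nodes, which then lie in $Z$. Hence almost all of them have their nodes in the set $Z'$ of Proposition \ref{states}.

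Define maps into the space of probabilities on $\mathbb P(V_2)$ by
\[
\Psi_0(x,\gamma)=\big(\mathsf e^-(x)\gamma\big)^{-1}_*m_x,\qquad\Psi_1(y,\gamma)=\big(\mathsf e^+(y)\gamma\big)^{-1}_*m_y.
\]
We may take $Z'$ and these maps to be Borel. Over points outside $Z'$, set both equal to $\gamma^{-1}_*m_0$ for some fixed probability $m_0$.

Since $k\ge2$, the identity component of $G$ preserves no probability on $\mathbb P(V_2)$. The stabilizer of any probability is therefore a closed subgroup that is not open, and so it is Haar-null. For each $y$, the level sets of $\Psi_1(y,\cdot)$ are cosets of such stabilizers. By Fubini's theorem, every level set of $\Psi_1$ is null.

Consider a path with nodes in $Z'$. By Proposition \ref{rules}, there is a pair of rules in our list that agrees with $\sP^\star$ and $\sQ^\star$ on this path. For that pair, $\Xi\in\Omega$, and \eqref{transport} and Proposition \ref{states} give
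\[
\Psi_1(y,\varpi(\Xi)\gamma)=\big(H^s_{z',y}\,Dg(z)\,H^u_{x,z}\,\mathsf e^-(x)\gamma\big)^{-1}_*m_y=\Psi_0(x,\gamma)
\]
for every $\gamma\in G$. So a set of positive measure is covered by countably many sets of the form \eqref{coin}. Each of these is null, a contradiction.

\emph{Proof of (b).} If (b) fails, the ergodic decomposition has a non-atomic part. So there are an invariant set $Z$ of positive volume and an invariant Borel function $\psi\colon Z\to[0,1]$ with null level sets. By Hopf's argument, an invariant function is constant along stable and unstable leaves after removing a null set. Apply this to $1_Z$ and to $\psi1_Z$. Almost every $g$-path with $z\in Z$ then has $x,y\in Z$ and $\psi(x)=\psi(y)$. Extend $\psi$ to $M$ with null level sets, and choose a pair of boxes with $\mu(Z\cap U_0)>0$. This contradicts Proposition \ref{key} for the data (ii), with $\Psi_0=\Psi_1=\psi$.\qed

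\subsection{Proof of Theorem A}
Let $r\ge2$ and take $g\in PH^r_\omega(M)$ as in Theorem B. The exponents of a symplectic map are symmetric about zero and $d$ is even, so the exponent zero has even multiplicity. Since all exponents of $g$ are simple, none is zero.

For $r=1$, first approximate $f$ in $C^1$ by a $C^\infty$ symplectic diffeomorphism \cite{Z}, which is still partially hyperbolic, and apply the previous case.\qed

\section{Applications}

Let $2\le r<\infty$ and let $B^r_\omega(M)$ be the class considered in \cite{M}. It consists of the accessible maps in $PH^r_\omega(M)$ with 2-dimensional center that are $\alpha$-pinched and $\alpha$-bunched for some $\alpha>0$. It is open, and non-uniform hyperbolicity is a $C^r$-open property in it \cite[Theorem A]{LMY}. Theorem A gives the following.

\begin{corol}
The non-uniformly hyperbolic diffeomorphisms form an open and dense subset of $B^r_\omega(M)$.
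\end{corol}

The next result is a $C^r$ closing lemma, and it contains the corollary of the introduction. Earlier results cover symplectic maps with 2-dimensional center near products \cite{XZ} and maps with 1-dimensional center \cite{GS}.

\begin{corol}
Let $2\le r\le\infty$. For every $f\in PH^r_\omega(M)$ and $x\in M$ there are symplectic diffeomorphisms arbitrarily $C^r$-close to $f$ for which $x$ is a hyperbolic periodic point. For generic $f\in PH^r_\omega(M)$, the hyperbolic periodic points are dense.
\end{corol}

\begin{proof}
Approximate $f$ by a non-uniformly hyperbolic $g$. By Katok's theorem \cite{K}, the hyperbolic periodic points of $g$ are dense in $\supp\mu=M$. Conjugating $g$ by a Hamiltonian diffeomorphism $C^\infty$-close to the identity moves one of them to $x$. Having a hyperbolic periodic point in a given open set is therefore a dense condition, and it is also open. Intersect over a countable basis of open sets.
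\end{proof}

Finally, the product examples of \cite[Section 8]{M} extend to fibers of any dimension and any topology.

\begin{corol}
Let $1\le r\le\infty$, let $A$ be a symplectic Anosov $C^r$ diffeomorphism, and let $g$ be a symplectic $C^r$ diffeomorphism of a closed manifold. If $A\times g$ is partially hyperbolic, then it can be $C^r$-approximated by non-uniformly hyperbolic symplectic diffeomorphisms. In particular, this holds for $A^n\times g$ whenever $n$ is large.
\end{corol}

\end{document}
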